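\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\diam}{diam}
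\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[Effective boundedness of Fano varieties]{On the effective boundedness of Fano varieties in terms of entropy and local volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $n$-dimensional $\QQ$-Fano variety $X$ satisfies $\alpha(X)\ge \Theta(X)/(en)$, where $\alpha$ is Tian's invariant and $\Theta$ is the Gaussian density of the K\"ahler--Ricci soliton to which $X$ degenerates. The linear dependence on $\Theta$ is optimal. We also show that $\Theta(X)$ is polynomially equivalent to the smallest local volume density $\theta(X)$. As a result we obtain an effective form of the Borisov--Alexeev--Borisov theorem for local volumes, with no stability assumption: $\alpha(X)^{-1}$, the anticanonical volume and the degrees of generators of the anticanonical ring are bounded by explicit constants times $\theta^{-(4n+1)}$, $\theta^{-(4n+1)(n-1)}$ and $\theta^{-2}$ respectively.
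\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The construction of a moduli space begins by placing all the objects in one parameter space of finite type. For smoothable K\"ahler--Einstein Fano varieties, Li, Wang and Xu \cite{LWX19} did this using the boundedness of Fano manifolds \cite{KMM92} and the analysis of Gromov--Hausdorff limits. Jiang \cite{Jia20} then treated all K-semistable $\QQ$-Fano varieties with volume bounded below, and Xu and Zhuang \cite{XZ21} showed that this boundedness comes from a lower bound on the local volumes of the singularities.

Moduli theory also has to deal with K-unstable varieties. Each $\QQ$-Fano variety degenerates canonically to a K\"ahler--Ricci soliton \cite{HL24,BLXZ23}, and the natural numerical invariant is then the entropy of that soliton. Here the known compactness results rest on Birkar's solution of the Borisov--Alexeev--Borisov (BAB) conjecture \cite{Bir21}, see for example \cite{GPSS18}, and they come without explicit constants. Moreover, any estimate that passes through minimal log discrepancies must be very large. Bie, Du and Yu \cite{BDY26} proved that $\epsilon$-lc Fano $n$-folds have volume at most $C(n)\epsilon^{-(2^n-n-1)}$, and that this exponent cannot be improved.

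In this paper we show that the picture is much better when singularities are measured by volume rather than by discrepancy. The exponents become polynomial in the dimension, and all constants are explicit.

\subsection{Main results}
Let $X$ be an $n$-dimensional complex $\QQ$-Fano variety. We write $V(X)=(-K_X)^n$ and
\[
\alpha(X)=\inf\{\lct(X;D)\mid 0\le D\sim_\QQ -K_X\},\qquad
\theta(X)=\inf_{x\in X}\frac{\hvol(x,X)}{n^n},
\]
where $\hvol$ is Li's normalized volume \cite{Li18} at a closed point. We put
\[
c_n=2^{-n(2n+1)}(n+1)^{-(3n+1)}.
\]
Our first main result is an effective BAB theorem for local volumes.

\begin{thm}\label{t-main}
Let $X$ be an $n$-dimensional $\QQ$-Fano variety and let $\theta=\theta(X)$. Then
\begin{enumerate}
\item $\alpha(X)\ge \dfrac{c_n}{en}\,\theta^{4n+1}$;
\item $V(X)\le 2n^{2n}(e/c_n)^{n-1}\,\theta^{-(4n+1)(n-1)}$;
\item the ring $\bigoplus_{m\ge0}H^0(X,-mK_X)$ is generated in degrees at most $d=2^n(n+1)^2\theta^{-2}$, by at most $d\,(1+nd/\alpha(X))^n$ elements.
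\end{enumerate}
In particular, $X$ embeds in a weighted projective space whose weights and dimension are polynomially bounded in $1/\theta$.
\end{thm}

The link between local volumes and $\alpha(X)$ is the \emph{Gaussian density} $\Theta(X)\in(0,1]$ (Definition \ref{d-Theta}). Up to the factor $e^{n}$, it is the weighted volume of Sun and Zhang \cite{SZ24}. For a Fano manifold, $\log\Theta(X)$ is the supremum of Perelman's entropy over the K\"ahler metrics in $2\pi c_1(X)$, normalized so that the Gaussian soliton has entropy zero \cite{DS20,HL24}. The central inequality of the paper is the following.

\begin{thm}\label{t-entropy}
Every $n$-dimensional $\QQ$-Fano variety satisfies
\[
\alpha(X)\ \ge\ \frac{\Theta(X)}{en}\qquad\text{and}\qquad V(X)\ \le\ 2n^{2n}\left(\frac{e}{\Theta(X)}\right)^{n-1}.
\]
For each $n\ge2$, the exponents $1$ and $n-1$ of $\Theta(X)$ are optimal.
\end{thm}

The density is a global invariant. The next theorem says that it can only be small if some local volume is small.

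\begin{thm}\label{t-local}
Every $n$-dimensional $\QQ$-Fano variety satisfies
\[
c_n\,\theta(X)^{4n+1}\ \le\ \Theta(X)\ \le\ \theta(X).
\]
For $n\ge 2$, the exponent $4n+1$ cannot be replaced by a number smaller than $n$, whatever the constant.
\end{thm}

Theorem \ref{t-entropy} has direct metric consequences.

\begin{cor}\label{c-soliton}
Let $X$ be a Fano manifold of dimension $n$.
\begin{enumerate}
\item For every $t<\Theta(X)/(en)$ there is a K\"ahler form $\omega\in2\pi c_1(X)$ with $\Ric(\omega)>t\omega$.
\item Let $(g,f)$ be a K\"ahler--Ricci soliton on $X$, normalized by $\Ric+\nabla^2f=g$ and $\Scal+|\nabla f|^2=2f$, and let $\Theta=(2\pi)^{-n}\int_Xe^{-f}dV_g$. Then
\[
\osc f\le \frac{en^2}{\Theta},\qquad \Scal+|\nabla f|^2\le\frac{8n^2}{\Theta},\qquad \diam(X,g)\le \frac{7n}{\sqrt\Theta}.
\]
\end{enumerate}
\end{cor}

We now sketch the proofs. Suppose that an anticanonical $\QQ$-divisor $D$ has a very large order $T$ along a valuation $v$ of log discrepancy one. We choose a smooth point $y\notin \Supp D$ and count the pluri-anticanonical sections whose orders along $v$ and at $y$ are \emph{both} small. Multiplying by a small power of the equation of $D$ makes the order along $v$ large and does not change the order at $y$. So the count is at most of size $n/T$. On the other hand, on a Fano variety the sum of two valuations is dominated by a single valuation, so the count is at least of size $\Theta(X)$. Comparing the two gives Theorem \ref{t-entropy}.

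For Theorem \ref{t-local} we need a lower bound for the Seshadri constants of $-K_X$. The Cartier index of $K_X$ at each point is at most $1/\theta$. The global index is the least common multiple of these numbers, and the resulting bound for it is exponential in $1/\theta$. So effective base point freeness for a Cartier multiple of $K_X$ is not enough. We run the X-method with the Weil divisors $-mK_X$ instead. The Euler characteristics that occur may have a huge period, but they satisfy a linear recurrence of order at most $(n+1)\theta^{-2}$, and this is what the method needs.

The paper is organized as follows. Section \ref{s-pre} contains the definitions and the results that we quote. Section \ref{s-two} proves the inequalities of Theorem \ref{t-entropy}. Section \ref{s-sections} constructs anticanonical sections of small degree. Section \ref{s-proof} deduces the inequalities of Theorems \ref{t-local} and \ref{t-main}. Section \ref{s-last} treats solitons and gives the examples for the optimality statements.

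\begin{rem}[Earlier work, and what is not proved here]\label{r-history}
The qualitative boundedness of $\QQ$-Fano varieties with $\theta$ or $\Theta$ bounded below follows from \cite{Bir21} and \cite{XZ21}. Our contribution is quantitative, and we construct no new moduli space.

Since $X$ is $\theta(X)$-lc, \cite[Theorem 1.1, Corollary 6.5]{BDY26} gives parts (1) and (2) of Theorem \ref{t-main} with exponents $2^n-1$ and $2^n-n-1$, and with constants that depend on BAB. Our exponents are smaller for $n\ge5$ and $n\ge8$ respectively. We do not know the optimal exponents in Theorem \ref{t-main}.

Zhang \cite{Zha26} used uniform very ampleness to bound the weighted volume of smooth polarized Fano fibrations from below, and Proposition \ref{p-seshadri} is a singular counterpart of that idea. Li and Zhang \cite{LZ26} proved a scalar curvature bound for K\"ahler--Ricci shrinkers that depends only on the dimension. An effective boundedness theorem in positive characteristic, in terms of the global $F$-signature, appears in \cite{EB26}.

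The use of a basis adapted to two valuations together with a summation formula is due to Xu and Zhuang \cite{XZ21}, and Proposition \ref{p-sum} is a form of the geodesic convexity in \cite{BLXZ23}. Section \ref{s-sections} adapts Koll\'ar's effective version \cite{Kol93} of the X-method.
\end{rem}

\section{Preliminaries}\label{s-pre}

We work over $\CC$ and follow the terminology of \cite{KM98}. Throughout, $X$ is a $\QQ$-Fano variety of dimension $n$, that is, a projective klt variety such that $L=-K_X$ is ample. We put $R_m=H^0(X,mL)$ and fix $r>0$ such that $rL$ is Cartier and globally generated. None of our estimates depends on $r$.

A \emph{divisorial valuation} is $v=c\cdot\ord_E$, where $c>0$ is real and $E$ is a prime divisor over $X$. Its log discrepancy is $A(v)=c\,A_X(E)$. The trivial valuation has $A=0$. For either kind of valuation, and for $t>0$, put
\[
\cF_v^{t}R_m=\{s\in R_m\mid v(s)\ge t\},\qquad
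\mu_v(t)=\lim_{m\to\infty,\ r|m}\frac{\dim R_m/\cF_v^{mt}R_m}{m^n}.
\]
For $v=c\cdot \ord_E$ we have $n!\,\mu_v(t)=V(X)-\vol(L-\frac tcE)$. The function $\mu_v$ is nondecreasing and bounded by $V(X)/n!$.

\begin{defn}\label{d-Theta}
The \emph{weighted volume} of $v$ and the \emph{Gaussian density} of $X$ are
\[
W(v)=e^{A(v)}\int_0^\infty e^{-t}\mu_v(t)\,dt,\qquad \Theta(X)=e^{-n}\inf_vW(v),
\]
where $v$ runs over the divisorial valuations and the trivial valuation.
\end{defn}

In the notation of \cite{HL24}, $W(v)=\frac{V(X)}{n!}e^{\tilde\beta(v)}$. By \cite{HL24,BLXZ23}, the infimum does not change if all valuations are allowed, and it is computed by the soliton degeneration. This is used only in Section \ref{ss-soliton}.

We need the following known results.

\begin{thm}[{\cite[Theorem 1, Corollary 2]{JM08}}]\label{t-JM}
Let $\fa_1,\dots,\fa_k$ be nonzero ideal sheaves on a normal $\QQ$-Gorenstein variety, and let $c>0$. There is an exact sequence
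\[
0\to\cJ_{k-1}\to\dots\to\cJ_0\to\cJ\big((\fa_1+\dots+\fa_k)^c\big)\to0
\]
in which each $\cJ_i$ is a finite direct sum of multiplier ideals $\cJ(\fa_1^{\lambda_1}\cdots\fa_k^{\lambda_k})$ with $\lambda_j\ge0$ and $\sum\lambda_j=c$. Moreover, $\cJ((\sum\fa_j)^c)$ is the sum of these multiplier ideals.
\end{thm}

In particular, if $(\sum\fa_j)^c$ is klt at a point, then so is some $\prod\fa_j^{\lambda_j}$ with $\sum\lambda_j=c$. The maximal ideal $\fm_x$ of a closed point has a reduction generated by $n$ elements, each of threshold at most $1$. Hence
\begin{equation}\label{e-lctm}
\lct(\fm_x)\le n.
\end{equation}

\begin{lem}[{\cite[Lemma 1.7]{BJ20}}]\label{l-BJ}
For a graded sequence $\fa_\bullet$ of ideals on a klt variety, not all zero,
\[
\sup_m\, m\cdot\lct(\fa_m)=\inf_w\frac{A(w)}{\inf_m w(\fa_m)/m},
\]
where $w$ runs over the divisorial valuations.
\end{lem}

This number is denoted by $\lct(\fa_\bullet)$. Recall that $\hvol(x,X)=\inf A(v)^n\vol(v)$, over the valuations centered at $x$.

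\begin{thm}\label{t-vol}
Let $x\in X$ be a closed point.
\begin{enumerate}
\item \cite[Theorem 27]{Liu18} The infimum defining $\hvol(x,X)$ may be taken over divisorial valuations. For every graded sequence $\fb_\bullet$ of $\fm_x$-primary ideals,
\[
\lct(\fb_\bullet)^n\cdot\lim_{m\to\infty}\frac{n!\,\ell(\cO_{X,x}/\fb_m)}{m^n}\ \ge\ \hvol(x,X).
\]
\item \cite[Theorem 1.3, Corollary 1.4]{XZ21} The Cartier index of $K_X$ at $x$ is at most $n^n/\hvol(x,X)$. A quotient of $\CC^n$ by a finite linear group $G$ acting freely in codimension one has normalized volume $n^n/|G|$.
\end{enumerate}
\end{thm}

\section{Two valuations and the $\alpha$-invariant}\label{s-two}

In this section all degrees $m$ are positive multiples of $r$.

\subsection{Dominating a sum of valuations}

\begin{lem}\label{l-convex}
Let $D_1,\dots,D_k\in|mL|$, let $\fa=\sum_j\cO_X(-D_j)$, and let $0<c<1/m$. If $(X,\fa^c)$ is klt, then $(X,\sum\lambda_jD_j)$ is klt for some $\lambda_j\ge0$ with $\sum\lambda_j=c$.
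\end{lem}

\begin{proof}
If $\sum\lambda_j=c$, then $-(K_X+\sum\lambda_jD_j)$ is ample. By Nadel vanishing, $\cJ(\sum\lambda_jD_j)$ has no higher cohomology. So Theorem \ref{t-JM} gives a finite resolution of $\cJ(\fa^c)=\cO_X$ by acyclic sheaves, and $H^0(\cJ_0)\to H^0(\cO_X)$ is surjective. Thus one of the ideals $\cJ(\sum\lambda_jD_j)$ has a nonzero global section. This section is a constant, so the ideal is trivial.
\end{proof}

\begin{prop}\label{p-sum}
Let $v,u$ be divisorial valuations and let $\lambda_0>A(v)+A(u)$. There is a divisorial or trivial valuation $w$ such that, for all $m$ and all nonzero $s\in R_m$,
\begin{equation}\label{e-dom}
\frac{w(s)}m-A(w)\ \ge\ \frac{v(s)+u(s)}m-\lambda_0.
\end{equation}
\end{prop}

\begin{proof}
Let $\tau$ be the supremum of $(v(s)+u(s))/m$ over all $m$ and all nonzero $s\in R_m$. If $\tau\le\lambda_0$, the trivial valuation works. Assume that $\tau>\lambda_0$.

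Let $\fa_m$ be the base ideal of the sections $s\in R_m$ with $v(s)+u(s)\ge m\lambda_0$. These ideals form a graded sequence and are not all zero. Choose $\kappa<1$ with $\kappa\lambda_0>A(v)+A(u)$. If $(X,\fa_m^{\kappa/m})$ were klt, Lemma \ref{l-convex} would give a klt pair $(X,\Gamma)$ with
\[
v(\Gamma)+u(\Gamma)\ge\kappa\lambda_0>A(v)+A(u),
\]
which is impossible. Hence $\lct(\fa_\bullet)\le\kappa<1$. By Lemma \ref{l-BJ}, there is a divisorial valuation $w_0$ with $\inf_m w_0(\fa_m)/m>A(w_0)$.

For real $\lambda<\tau$, put
\[
g(\lambda)=\inf\{w_0(s)/m\ \mid\ 0\ne s\in R_m,\ v(s)+u(s)\ge m\lambda\},
\]
the infimum being taken over $m$ as well. The function $g$ is finite and nondecreasing. Taking products of powers of sections shows that it satisfies the convexity inequality for rational weights, so it is convex. We have $g(0)=0$, because $rL$ is globally generated, and $g(\lambda_0)>A(w_0)>0$. Therefore $g$ has a supporting line at $\lambda_0$ of some slope $\sigma>0$, and
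\[
g(\lambda)\ge A(w_0)+\sigma(\lambda-\lambda_0)\qquad\text{for all }\lambda<\tau.
\]
Given $s$, let $\lambda$ increase to $(v(s)+u(s))/m$. We obtain \eqref{e-dom} for $w=w_0/\sigma$.
\end{proof}

For $a,b>0$ define
\[
N_m(a,b)=\dim R_m\big/\big(\cF_v^{ma}R_m+\cF_u^{mb}R_m\big).
\]

\begin{cor}\label{c-lower}
For any two divisorial valuations $v$ and $u$,
\[
\liminf_{m\to\infty}\int_0^\infty\!\!\int_0^\infty e^{-a-b}\,\frac{N_m(a,b)}{m^n}\,da\,db\ \ge\ e^{\,n-A(v)-A(u)}\,\Theta(X).
\]
\end{cor}

\begin{proof}
Two filtrations of a finite dimensional vector space have a common adapted basis. Let $\{s_i\}$ be such a basis of $R_m$ for $v$ and $u$. Then $N_m(a,b)$ is the number of $i$ with $v(s_i)<ma$ and $u(s_i)<mb$. Take $\lambda_0$ and $w$ as in Proposition \ref{p-sum}. We get
\[
\iint e^{-a-b}N_m(a,b)\,da\,db=\sum_ie^{-(v(s_i)+u(s_i))/m}\ \ge\ e^{A(w)-\lambda_0}\sum_ie^{-w(s_i)/m}.
\]
At least $\dim R_m/\cF_w^{mt}R_m$ of the $s_i$ satisfy $w(s_i)<mt$. Hence
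\[
\sum_ie^{-w(s_i)/m}\ \ge\ \int_0^\infty e^{-t}\dim\big(R_m/\cF_w^{mt}R_m\big)\,dt .
\]
So the $\liminf$ in the statement is at least $e^{-\lambda_0}W(w)\ge e^{n-\lambda_0}\Theta(X)$. Now let $\lambda_0$ decrease to $A(v)+A(u)$.
\end{proof}

\subsection{The inequalities of Theorem \ref{t-entropy}}

\begin{prop}\label{p-alpha}
We have $\alpha(X)\ge\Theta(X)/(en)$.
\end{prop}

\begin{proof}
Let $v$ be a divisorial valuation, scaled so that $A(v)=1$. Let $0\neq s\in R_k$ with $r|k$, and suppose that $T=v(s)/k$ is positive. We must show that $T\le en/\Theta(X)$.

Choose a smooth point $y\in X$ with $s(y)\ne0$, and let $u=\ord_y$. Then $A(u)=n$ and $\mu_u(b)\le b^n/n!$. We claim that for all $a,b>0$,
\begin{equation}\label{e-upper}
\limsup_{m\to\infty}\frac{N_m(a,b)}{m^n}\ \le\ \frac{na}{T}\,\mu_u(b).
\end{equation}
For $a\ge T$ this is clear, because $N_m(a,b)\le\dim R_m/\cF_u^{mb}R_m$.

Suppose that $a<T$. For large $m$, put $j=\lceil ma/(kT)\rceil$ and $m'=m-jk>0$. Then $s^jR_{m'}\subset\cF_v^{ma}R_m$. Since $s(y)\ne0$, multiplication by $s^j$ induces an injection
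\[
R_{m'}/\cF_u^{mb}R_{m'}\hookrightarrow R_m/\cF_u^{mb}R_m,
\]
and its image lies in the image of $\cF_v^{ma}R_m$. As $m'\le m$, it follows that
\[
N_m(a,b)\le\dim R_m/\cF_u^{mb}R_m-\dim R_{m'}/\cF_u^{m'b}R_{m'}.
\]
Since $m'/m\to1-a/T$, the right hand side divided by $m^n$ tends to
\[
\big(1-(1-a/T)^n\big)\mu_u(b)\le \frac{na}{T}\mu_u(b).
\]
This proves \eqref{e-upper}.

The functions $N_m/m^n$ are uniformly bounded. Corollary \ref{c-lower} and Fatou's lemma therefore give
\[
e^{-1}\Theta(X)\ \le\ \frac nT\int_0^\infty ae^{-a}\,da\int_0^\infty\frac{b^n}{n!}e^{-b}\,db=\frac nT .\qedhere
\]
\end{proof}

\begin{lem}\label{l-volume}
We have $V(X)\le2n^{n+1}\alpha(X)^{1-n}$.
\end{lem}

\begin{proof}
Write $\alpha=\alpha(X)$. For a smooth point $y$ and a nonzero $s\in R_m$ we have
\begin{equation}\label{e-ord}
\ord_y(s)\le mn/\alpha.
\end{equation}
By \cite{MM86}, a general point of $X$ lies on a rational curve of $L$-degree at most $2n$. So there is a dominant morphism $h:\PP^1\times U\to X$, where $U$ is smooth of dimension $n-1$ and $h^*L$ has degree at most $2n$ on the curves $\PP^1\times\{z\}$. Choose a point $(t_0,z_0)$ at which $h$ is \'etale. Its image $y$ is a smooth point.

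Filter $R_m$ by the order of vanishing $\nu$ of $h^*s$ along $\PP^1\times\{z_0\}$. We have $\nu\le\ord_y(s)\le mn/\alpha$. The $\nu$-th graded piece injects into $H^0(\PP^1,h^*(mL))\otimes\mathrm{Sym}^\nu T_{z_0}^*U$. Hence
\[
\dim R_m\le(2nm+1)\binom{\lfloor mn/\alpha\rfloor+n-1}{n-1}.
\]
Letting $m\to\infty$ gives $V(X)\le2n^2(n/\alpha)^{n-1}$.
\end{proof}

Proposition \ref{p-alpha} and Lemma \ref{l-volume} give the two inequalities of Theorem \ref{t-entropy}. Their optimality is shown in Example \ref{ex-wps}.

\section{Anticanonical sections at a given point}\label{s-sections}

In this section $m$ is an arbitrary integer, and $|mL|$ is a linear system of Weil divisors. We fix an integer $q$ such that the Cartier index of $K_X$ at every point is at most $q$, and we put
\[
Q=(n+1)q^2,\qquad M=2^nQ.
\]

\subsection{Nonvanishing along a log canonical center}

\begin{lem}\label{l-nonvan}
Let $\Gamma\sim_\QQ\lambda L$ be an effective $\QQ$-divisor and let $Z\subset X$ be a subvariety. Assume either that $\Gamma=0$ and $Z=X$, or that $(X,\Gamma)$ is lc at the generic point of $Z$ and $Z$ is an lc center. Then there are an integer $m$ with $\lambda<m\le\lambda+Q$ and a divisor $D\in|mL|$ such that $Z\not\subset\Supp D$.
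\end{lem}

\begin{proof}
Let $r_0\le q$ be the Cartier index of $K_X$ at the generic point of $Z$. We only consider multiples $m$ of $r_0$, and we fix a Weil divisor representing $L$.

\emph{Step 1: choice of a boundary when $Z\neq X$.}
Choose a Cartier divisor $H\in|kL|$ that contains $Z$ but contains none of the finitely many lc centers that properly contain $Z$. Take a log resolution $\pi:Y\to X$ with a simple normal crossing divisor $\sum E_j$ that supports the exceptional locus, $\pi^*L$, $\pi^*\Gamma$ and $\pi^*H$. We may assume that one of the $E_j$ is an lc place with center $Z$. We may also assume that $\pi^*L-F$ is ample for some effective $\QQ$-divisor $F=\sum f_jE_j$ \cite[Proposition 2.61]{KM98}.

Put $a_j=A_{X,\Gamma}(E_j)$, $a_j^0=A_X(E_j)>0$ and $h_j=\ord_{E_j}H$. Let $J$ be the set of $j$ with $Z\subset\pi(E_j)$, so that $a_j\ge0$ for $j\in J$. Choose rational numbers $0<\delta'\le\delta\ll1$ with $\delta'f_j<\delta a_j^0$ for all $j$, and let
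\[
c=\min_{j\in J,\ h_j>0}\frac{(1-\delta)a_j+\delta a_j^0-\delta'f_j}{h_j}>0.
\]
Then $c=O(\delta)$. So for small $\delta$ we have $ck+\delta'\le1$, and the minimum is attained only at indices with $a_j=0$. By the choice of $H$, these indices satisfy $\pi(E_j)=Z$. After slightly increasing one of the $f_j$, the minimum is attained at a single index. Call the corresponding divisor $E$.

Define $B=\sum b_jE_j$ by
\[
K_Y+B=\pi^*\big(K_X+(1-\delta)\Gamma+cH\big)+\delta'F.
\]
The coefficient of $E$ in $B$ is $1$. We have $b_j<1$ for all other $j\in J$, and $b_j\ge0$ whenever $E_j$ is not exceptional. For $m\ge\lambda$, the divisor
\[
m\pi^*L-K_Y-B\ \sim_\QQ\ \big(m+1-(1-\delta)\lambda-ck\big)\pi^*L-\delta'F
\]
is ample.

\emph{Step 2: reduction to an Euler characteristic.}
If $Z\neq X$, put
\[
G_m=\lceil m\pi^*L-B\rceil+E,\qquad P=E.
\]
Since $r_0|m$, the coefficient of $E$ in $m\pi^*L$ is an integer. For $m\ge\lambda$, Kawamata--Viehweg vanishing on $Y$ and on $E$ gives
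\[
H^1(Y,G_m-E)=0,\qquad H^i(E,G_m|_E)=0\quad(i>0).
\]
So if $\chi(E,G_m|_E)\ne0$, there is a section of $G_m$ that does not vanish identically on $E$. We have $\pi_*G_m\le mL$, and $G_m$ and $m\pi^*L$ have the same coefficient along $E$. Hence this section defines a divisor $D\in|mL|$ with $\ord_ED=0$. As $D$ is effective and $\QQ$-Cartier, this means that $Z\not\subset\Supp D$.

When $mL$ is Cartier, $G_m=m\pi^*L+G_0$. The components of $G_0$ with negative coefficient have index outside $J$, so they miss the generic fiber of $E\to Z$. Thus $\pi_*\cO_E(G_0)\ne0$, and $\chi(E,G_m|_E)=h^0(E,G_m|_E)$ is positive for all large and divisible $m$.

If $Z=X$, take a log resolution $\pi:Y\to X$ with a simple normal crossing divisor $\sum E_j$ that supports $\pi^*L$ and the exceptional locus. Define $B=\sum b_jE_j$ by $K_Y+B=\pi^*K_X$, and put $G_m=\lceil m\pi^*L-B\rceil$ and $P=Y$. For $m\ge0$ the divisor $G_m$ has no higher cohomology, and $H^0(Y,G_m)\subset H^0(X,mL)$. Also $G_0\ge0$, because $X$ is klt.

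In both cases, the function
\[
\chi(t)=\chi(P,G_{r_0t}|_P),\qquad t\in\mathbb Z,
\]
is nonzero for arbitrarily large $t$. It remains to find $t$ with $\lambda<r_0t\le\lambda+Q$ and $\chi(t)\ne0$.

\emph{Step 3: a short recurrence.}
Write $\pi^*L=\sum \ell_jE_j$, and let $\varphi_j(t)$ be the fractional part of $b_j-r_0t\ell_j$. Then
\[
G_{r_0t}=r_0t\,\pi^*L+\sum_j\varphi_j(t)E_j+(\text{a $\QQ$-divisor independent of }t).
\]
By the Hirzebruch--Riemann--Roch theorem on $P$, the function $\chi(t)$ is a linear combination of functions
\[
t^i\varphi_{j_1}(t)\cdots\varphi_{j_l}(t),\qquad i\le n,\quad P\cap E_{j_1}\cap\dots\cap E_{j_l}\ne\emptyset.
\]
Indeed, if this intersection is empty, then the class $E_{j_1}\cdots E_{j_l}$ vanishes on $P$.

Fix such a term. Let $x\in Z$ be the image of a point of the intersection, and let $r_x$ be the Cartier index of $K_X$ at $x$. Then $r_0|r_x$ and $r_x\le q$, and the numbers $r_x\ell_{j_1},\dots,r_x\ell_{j_l}$ are integers. So the functions $\varphi_{j_1},\dots,\varphi_{j_l}$ have the \emph{common} period $r_x/r_0$, which is at most $q'=\lfloor q/r_0\rfloor$.

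Let $S$ be the shift operator $t\mapsto t+1$. It follows that $\chi$ is annihilated by
\[
\prod_{d=1}^{q'}(S^d-1)^{n+1}.
\]
This is a monic polynomial in $S$ of degree at most $(n+1)q'^2$. If $\chi$ vanished at $(n+1)q'^2$ consecutive integers, it would vanish at all larger integers, contrary to Step 2. Hence $\chi(t)\neq0$ for some $t$ with
\[
\lambda<r_0t\le\lambda+r_0(n+1)q'^2\le\lambda+Q.\qedhere
\]
\end{proof}

\subsection{Freeness, Seshadri constants and generators}

\begin{thm}\label{t-free}
For every closed point $p\in X$ there are an integer $1\le m\le M$ and a divisor in $|mL|$ that does not contain $p$.
\end{thm}

\begin{proof}
Recall that a pair which is lc but not klt at $p$ has a unique minimal lc center through $p$, and that this center lies in all the other lc centers through $p$ \cite[Proposition 1.5]{Kaw97}.

Start with $\Gamma_0=0$ and $Z_0=X$. Suppose that we have $\Gamma_j\sim_\QQ\lambda_jL$ such that $(X,\Gamma_j)$ is lc at $p$, with minimal lc center $Z_j$ through $p$ if $j>0$. Lemma \ref{l-nonvan} gives $D_j\in|m_jL|$ with $1\le m_j\le\lambda_j+Q$ and $Z_j\not\subset\Supp D_j$. If $p\notin\Supp D_j$, we stop.

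Otherwise let $\gamma_j=\lct_p(X,\Gamma_j;D_j)$. It is positive, because $D_j$ contains no lc center through $p$. It is at most $1$, because $D_j$ is an integral divisor through $p$. Put $\Gamma_{j+1}=\Gamma_j+\gamma_jD_j$. The new minimal center $Z_{j+1}$ lies in $Z_j\cap\Supp D_j$, so $\dim Z_{j+1}<\dim Z_j$.

The process therefore stops at some $j\le n$. From $\lambda_{j+1}\le2\lambda_j+Q$ we get $\lambda_j\le(2^j-1)Q$, and so $m_j\le2^jQ\le M$.
\end{proof}

Let $\varepsilon(X)$ be the infimum of $(L\cdot C)/\mult_pC$ over all integral curves $C\subset X$ and all closed points $p\in C$.

\begin{cor}\label{c-free}
We have $\varepsilon(X)\ge M^{-2}$, and the ring $R=\bigoplus_{m\ge0}R_m$ is generated in degrees at most $(n+1)M$.
\end{cor}

\begin{proof}
Let $p\in C$. By Theorem \ref{t-free}, some $D_0\in|m_0L|$ with $m_0\le M$ avoids $p$. Since $L$ is ample, $D_0$ meets $C$ at a point $p'$. Choose $D_1\in|m_1L|$ with $m_1\le M$ that avoids $p'$. The divisor $m_0m_1L$ is Cartier at $p$ and at $p'$. The pencil spanned by $m_1D_0$ and $m_0D_1$ has a member $G$ through $p$. This member is not $m_1D_0$, so it avoids $p'$ and does not contain $C$. Therefore
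\[
M^2\,(L\cdot C)\ge G\cdot C\ge\mult_pC.
\]

For the second claim, let $R'\subset R$ be the subalgebra and $I\subset R$ the ideal generated by $R_1,\dots,R_M$. By Theorem \ref{t-free}, $I$ is primary to the irrelevant ideal, so $R$ is finite over $R'$. An element $s\in R_m$ with $m\ge(n+1)M$ thus satisfies a monic equation whose $i$-th coefficient lies in $R'_{im}\subset I^{i(n+1)}$. So $s$ lies in the integral closure of $I^{n+1}$.

The cone over $X$ with respect to $rL$ is klt \cite[Lemma 3.1]{Kol13}. The normal variety $\Spec R$ is a finite cover of this cone, \'etale in codimension one. Hence it is klt and has rational singularities \cite[5.20, 5.22]{KM98}. The Brian\c{c}on--Skoda theorem for rational singularities of dimension $n+1$ states that $\overline{I^{n+1}}\subset I$ \cite[Theorem 2.1]{LT81}. So $s\in I$, and $s$ is a sum of products of elements of smaller degree.
\end{proof}

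\section{Proof of Theorems \ref{t-local} and \ref{t-main}}\label{s-proof}

\begin{prop}\label{p-seshadri}
We have
\[
\frac{\theta(X)}{e^n\,n!}\left(\frac1n+\frac1{\varepsilon(X)}\right)^{-n}\ \le\ \Theta(X)\ \le\ \theta(X).
\]
\end{prop}

\begin{proof}
Let $v$ be a divisorial valuation centered at a closed point, scaled so that $A(v)=n$. Then $\mu_v(t)\le\vol(v)t^n/n!$, so
\[
e^{-n}W(v)\le\vol(v)=A(v)^n\vol(v)/n^n.
\]
This gives the upper bound.

For the lower bound, let $w$ be a divisorial valuation and put $A=A(w)$. Since $\mu_w$ is nondecreasing,
\[
W(w)\ge e^A\int_A^\infty e^{-t}\mu_w(A)\,dt=\mu_w(A).
\]
The trivial valuation has weighted volume $V(X)/n!\ge\mu_w(A)$. So it suffices to bound $\mu_w(A)$ from below.

Choose a closed point $p$ in the closure of the center of $w$, and a rational number $0<\varepsilon<\varepsilon(X)$. Let $\sigma$ be the blow-up of $\fm_p$ and let $E_p$ be its exceptional Cartier divisor. Then $\sigma^*L-\varepsilon(X)E_p$ is nef, and $\sigma^*L-tE_p$ is ample for small $t>0$. Hence $\sigma^*L-\varepsilon E_p$ is ample. By Serre vanishing and \cite[Lemma 5.4.24]{Laz04}, the map $R_m\to\cO_{X,p}/\fm_p^{m\varepsilon}$ is surjective for large and divisible $m$.

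Put $\fa_t=\{f\in\cO_{X,p}\mid w(f)\ge t\}$ and
\[
\fb_m=\sum_{i=0}^m\fa_{iA}\cdot\fm_p^{\lceil(m-i)\varepsilon\rceil}.
\]
This is a graded sequence of $\fm_p$-primary ideals. For $m$ as above, $\fb_m$ contains $\fa_{mA}+\fm_p^{m\varepsilon}$, so
\begin{equation}\label{e-length}
\dim R_m/\cF_w^{mA}R_m\ \ge\ \ell(\cO_{X,p}/\fb_m).
\end{equation}

Suppose that $\fb_m^c$ is klt at $p$. By Theorem \ref{t-JM}, there are $\lambda_i\ge0$ with sum $c$ such that $\prod_i\big(\fa_{iA}\cdot\fm_p^{\lceil(m-i)\varepsilon\rceil}\big)^{\lambda_i}$ is klt at $p$. Testing with $w$ gives $\sum\lambda_i\,i<1$. By \eqref{e-lctm} we also have $\sum\lambda_i(m-i)\varepsilon<n$. Together these give $cm<1+n/\varepsilon$. Hence $\lct(\fb_\bullet)\le1+n/\varepsilon$.

Theorem \ref{t-vol}(1) and \eqref{e-length} now yield
\[
\mu_w(A)\ \ge\ \frac{\theta(X)\,n^n}{n!\,(1+n/\varepsilon)^n}.
\]
Finally, let $\varepsilon$ tend to $\varepsilon(X)$.
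\end{proof}

\begin{proof}[Proof of Theorem \ref{t-local}]
Write $\theta=\theta(X)$. By Theorem \ref{t-vol}(2), we may take $q=\lfloor1/\theta\rfloor$ in Section \ref{s-sections}. Corollary \ref{c-free} gives
\[
\frac1n+\frac1{\varepsilon(X)}\le2M^2\le2^{2n+1}(n+1)^2\theta^{-4}.
\]
Since $e^nn!\le(n+1)^{n+1}$, Proposition \ref{p-seshadri} gives $c_n\theta^{4n+1}\le\Theta(X)\le\theta$. The last assertion is Example \ref{ex-hyp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Parts (1) and (2) follow from the inequalities of Theorems \ref{t-entropy} and \ref{t-local}. The degree bound in (3) is Corollary \ref{c-free} with $q=\lfloor1/\theta\rfloor$. Inequality \eqref{e-ord} holds for all $m\ge1$, so a section in $R_m$ is determined by its jet of order $\lfloor mn/\alpha(X)\rfloor$ at a smooth point. Hence $\dim R_m\le(1+mn/\alpha(X))^n$. Summing over $m\le d$ bounds the number of generators.
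\end{proof}

\begin{rem}\label{r-free}
If $-kK_X$ is Cartier and globally generated, then $\varepsilon(X)\ge1/k$ and Section \ref{s-sections} is not needed. Propositions \ref{p-alpha} and \ref{p-seshadri} then give
\[
\alpha(X)\ \ge\ \frac{\theta(X)}{e^{n+1}\,n\cdot n!\,(k+1/n)^n}.
\]
For a Fano manifold, $\theta(X)=1$ and one may take $k=\binom{n+1}2$ by \cite{AS95}. In this case $\Theta(X)\ge n^{-O(n)}$, so the bounds in Corollary \ref{c-soliton} become explicit functions of the dimension.
\end{rem}

\section{K\"ahler--Ricci solitons and examples}\label{s-last}

\subsection{Proof of Corollary \ref{c-soliton}}\label{ss-soliton}
The greatest lower bound on the Ricci curvature in $2\pi c_1(X)$ is at least $\min\{1,\frac{n+1}n\alpha(X)\}$, see \cite{Sze11}. So (1) follows from Theorem \ref{t-entropy} and $\Theta(X)\le1$.

For (2), put $f_0=f-\min f$ and let $v$ be the valuation defined by the soliton vector field. We use the standard correspondence between moment maps and valuations, for which see \cite{HL24,SZ24}. The valuation $v$ is monomial along the minimum locus of $f$, and its weights are the eigenvalues of $\nabla^2f$ on the complex normal space. Hence $\Delta f=2A(v)$ on that locus. Moreover,
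\[
\mu_v(t)=(2\pi)^{-n}\,\mathrm{Vol}_g\{f_0<t\},\qquad \osc f=\sup\{v(s)/m\mid 0\neq s\in R_m\}.
\]
Since $\Scal+\Delta f=2n$, our normalization gives $\min f=n-A(v)$. Therefore $\Theta=e^{-n}W(v)$. The soliton valuation minimizes $W$ \cite{DS20,HL24}, so $\Theta=\Theta(X)\le1$.

A compact shrinking soliton has $\Scal\ge0$, so $\min f\ge0$ and $A(v)\le n$. The inequality $v(D)\le A(v)/\alpha(X)$, for $0\le D\sim_\QQ L$, holds for monomial valuations as well. By Theorem \ref{t-entropy},
\[
\osc f\le\frac{A(v)}{\alpha(X)}\le\frac{en^2}{\Theta},\qquad
\Scal+|\nabla f|^2=2f\le2n+\frac{2en^2}\Theta\le\frac{8n^2}\Theta .
\]

Finally, let $\gamma:[0,\ell]\to X$ be a minimizing unit speed geodesic, and let $\phi(s)=\sin(\pi s/\ell)$. The second variation formula gives
\[
\int_0^\ell\Ric(\gamma',\gamma')\,\phi^2\,ds\le(2n-1)\int_0^\ell\phi'^2\,ds.
\]
Substitute $\Ric(\gamma',\gamma')=1-(f_0\circ\gamma)''$ and integrate by parts twice. Using $0\le f_0\le\osc f$, we get
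\[
\frac\ell2\le\frac{(2n-1)\pi^2}{2\ell}+\int_0^\ell(f_0\circ\gamma)\,(\phi^2)''\,ds\le\frac{(2n-1)\pi^2}{2\ell}+\frac{2\pi}\ell\osc f.
\]
Hence $\ell^2\le(\pi^2+4\pi e)n^2/\Theta<49n^2/\Theta$. \qed

\subsection{Sharpness}
Fix $n\ge2$.

\begin{exmp}\label{ex-wps}
Let $X=\PP(1^n,a)$, so that $-K_X=\cO(n+a)$. Then
\[
\theta(X)=\frac1a,\qquad \alpha(X)\le\frac1{n+a},\qquad V(X)=\frac{(n+a)^n}a\ge a^{n-1}.
\]
The line bundle $\cO(a)$ is ample and globally generated, so $\varepsilon(X)\ge1$. By Proposition \ref{p-seshadri},
\[
\frac{1}{e^{n+1}n!\,a}\le\Theta(X)\le\frac1a.
\]
Letting $a\to\infty$ shows that both exponents in Theorem \ref{t-entropy} are optimal.
\end{exmp}

\begin{exmp}\label{ex-hyp}
For odd $k\ge3$, consider the hypersurface of degree $2nk$
\[
X_k=\{x^{nk}+y_1^{2n}+\dots+y_n^{2n}+xz^2=0\}\subset\PP(2,k,\dots,k,nk-1).
\]
It is modeled on the series of Johnson and Koll\'ar \cite{JK01} in dimensions two and three.

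The punctured affine cone over $X_k$ is smooth. The stabilizers of the $\mathbb G_m$-action have order at most $nk$. They are trivial outside $\{x=z=0\}\cup\{y_1=\dots=y_n=0\}$, which has codimension at least two, and they have order $k$ along $\{x=z=0\}$. So $X_k$ is a $\QQ$-Fano variety with $-K_{X_k}=\cO(1)$, and Theorem \ref{t-vol}(2) gives $1/(nk)\le\theta(X_k)\le1/k$. Its volume is
\[
V(X_k)=\frac{2nk}{2k^n(nk-1)}\le\frac2{k^n}.
\]
Testing with the trivial valuation and using $e^nn!\ge n^n$, we obtain
\[
\Theta(X_k)\le\frac{V(X_k)}{e^n\,n!}\le\frac{2}{(nk)^n}\le2\,\theta(X_k)^n.
\]
Since $\theta(X_k)\to0$, the exponent in Theorem \ref{t-local} must be at least $n$.
\end{exmp}

\end{document}
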